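\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Hq}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\jx}{\langle x\rangle}
\allowdisplaybreaks

\title[A stable blow-down singularity]{A stable blow-down singularity of the mean curvature flow in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53E10, 53C42}
\keywords{Self-shrinkers, high codimension, stability, generic singularities}

\begin{document}

\begin{abstract}
We construct a properly embedded self-shrinker in $\R^7$, diffeomorphic to the blow-up of $\mathbb C^2$ at a point, and prove that it is $F$-stable in $\R^N$ for every $N\ge7$. It appears to be the first orientable stable self-shrinker other than the plane and the round sphere. We then prove that it models the first singularity of an open set of closed mean curvature flows. Thus generic singularities need not be cylindrical, or even of codimension one, already for simply connected four-manifolds. The same argument proves the nonlinear stability of the M\"obius shrinker in $\R^4$, answering a question of Braxton, Lee and Zhu. In the opposite direction, under a symmetry assumption, orientable stable self-shrinkers of codimension two are planes or round spheres.
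\end{abstract}

\maketitle

\section{Introduction}

A family of $n$-dimensional submanifolds $M_t\subset\R^N$ moves by \emph{mean curvature flow} if $\partial_tx=H$, where $H$ is the trace of the second fundamental form $B$. Its singularities are modelled on \emph{self-shrinkers}, the solutions of
\begin{equation}\label{shr}
H=-\tfrac12x^\perp .
\end{equation}
These are the critical points of the Gaussian area $F$. A self-shrinker is \emph{$F$-stable} if every compactly supported variation has nonnegative second variation, once the centre and the scale of the Gaussian are suitably varied as well. Stable self-shrinkers are the candidates for singularities that cannot be perturbed away. For hypersurfaces they were classified by T.~Colding and W.~Minicozzi.

\begin{thm}[\cite{CM}]\label{thmCM}
A properly embedded $F$-stable self-shrinker $M^n\subset\R^{n+1}$ is a hyperplane or the round sphere $\mathbb S^n(\sqrt{2n})$.
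\end{thm}

In \emph{higher codimension}, a central question is when the singularities are nevertheless those of hypersurfaces. Quadratic pinching is one sufficient condition \cite{AB,Naff}. In particular, D.~Impera, M.~Rimoldi and F.~Ruatta \cite{IRR} proved that properly immersed self-shrinkers with $|B|^2\le\frac4{3n}|H|^2$ are planes or generalized cylinders. One would like to know whether genericity can replace the curvature assumption. Stability does force closed self-shrinkers with parallel principal normal to be round \cite{ALW}, and oriented Lagrangian self-shrinkers in $\R^4$ to be planes \cite{LL}. Our first result is a statement of this kind with no assumption on the curvature.

\begin{thm}\label{thm2}
Let $M^n\subset\R^{n+2}$, $n\ge2$, be a connected, orientable, properly embedded, $F$-stable self-shrinker. Suppose that $M$ is invariant under $x\mapsto-x$, or under a connected group of rotations with no nonzero fixed vector. Then $M$ is a plane or a round sphere.
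\end{thm}

To our knowledge, only one stable self-shrinker other than planes and spheres has been found. K.~Braxton, T.-K.~Lee and J.~Zhu \cite{BLZ} recently proved the $F$-stability of the explicit Lagrangian \emph{M\"obius shrinker}
\[
\{(e^{2i\theta}\cosh u,\ \sqrt2\,e^{-i\theta}\sinh u)\}\subset\mathbb C^2
\]
of Y.-I.~Lee and M.-T.~Wang \cite{LW}. This surface is not orientable, so it is not a multiplicity-one tangent flow of any orientable flow. Moreover their theorem is linear, and they ask whether the singularity occurs for a closed flow and persists under perturbation.

Our main result produces a simply connected stable singularity, at both the linear and the nonlinear level.

\begin{thm}\label{main}
There is a properly embedded, asymptotically conical, $U(2)$-invariant self-shrinker $\Sigma^4\subset\R^7$, diffeomorphic to the total space of $\mathcal O_{\mathbb{CP}^1}(-1)$, with the following properties.
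\begin{enumerate}
\item[(i)] $\Sigma$ lies in no hyperplane, $|H|>0$, and $|B|^2\le C|H|^2$ for some constant $C$.
\item[(ii)] $\Sigma$ is $F$-stable in $\R^N$ for every $N\ge7$.
\item[(iii)] Let $Y^4\subset\R^N$, $N\ge7$, be any closed connected submanifold. There is a nonempty $C^1$-open set of smooth embeddings of $Y\#\overline{\mathbb{CP}}{}^2$ in $\R^N$ whose mean curvature flow has exactly one singular point $x_*$ at its first singular time $T$. The singularity is of Type~I, and $(T-t)^{-1/2}(M_t-x_*)$ converges locally smoothly, with multiplicity one, to a rotation of $\Sigma$.
\end{enumerate}
\end{thm}

For $Y=\mathbb S^4$ we obtain simply connected flows with a singularity of codimension three that no small perturbation removes. The group $U(2)$ fixes no nonzero vector of $\R^7$, so Theorem \ref{thm2} fails in codimension three. The flow $\sqrt{-t}\,\Sigma$ contracts a two-sphere of self-intersection $-1$. It is therefore an analogue, on the same manifold, of the Ricci soliton of Feldman, Ilmanen and Knopf \cite{FIK}, whose linear stability is due to Naff and Ozuch \cite{NO}. The parallel between that soliton and the mean curvature flow was drawn in \cite{BLZ}.

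The proof of (iii) also answers the question of \cite{BLZ}.

\begin{thm}\label{mob}
For every closed connected surface $Y\subset\R^4$, the conclusion of Theorem \ref{main}(iii) holds for embeddings of $Y\#\mathbb{RP}^2$ in $\R^4$, with the M\"obius shrinker in place of $\Sigma$.
\end{thm}

We use the Hopf-map symmetry of the Lawson--Osserman cone \cite{LO} and of its coassociative smoothings \cite{HL}. Expanders with this symmetry were studied in \cite{Lee}. As in \cite{BLZ}, we separate variables in the second variation and divide by the positive eigensections given by rigid motions. The main difficulty is that $\Sigma$ is not explicit. We obtain it by shooting inside a region chosen so that the inequalities defining the region control every mode of the second variation. For (iii) we use a decay iteration in the manner of Allard and Almgren \cite{AA}, with the squared distance function of \cite{AmS} as a barrier at infinity. Closed flows with prescribed tangent flows were constructed in \cite{LZ,CLSZ}. What matters in (iii) is that the set of initial data is open.

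\begin{rem}
We do not prove that $\Sigma$ is unique. We also do not exclude one $U(2)$-invariant Jacobi field besides those given by rotations. The proof of (iii) covers both possibilities. We do not know whether the symmetry assumption in Theorem \ref{thm2} is necessary.
\end{rem}

Section \ref{s2} fixes the notation. In Section \ref{s3} we construct $\Sigma$, and in Section \ref{s4} we estimate its index form. Theorem \ref{thm2} is proved in Section \ref{s5}, and Theorems \ref{main} and \ref{mob} in Section \ref{s6}.

\section{Geometric setup and notation}\label{s2}

\subsection{The second variation}
Let $r=|x|$, $\jx=(1+r^2)^{1/2}$, $f=r^2/4$ and $\Delta_f=\Delta-\langle\nabla f,\nabla\,\cdot\,\rangle$. Integrals over a self-shrinker $M$ are taken with the weight $e^{-f}$, and $\|\cdot\|$ is the weighted $L^2$ norm. Proper self-shrinkers have polynomial volume growth \cite{DX}. We have $\Delta_fx=-x/2$ and $\Delta_ff=n/2-f$.

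If $S_V$ denotes the shape operator of a normal field $V$, the index form is
\[
Q(V)=\int_M\Big(|\nabla^\perp V|^2-|S_V|^2-\tfrac12|V|^2\Big)=-\int_M\langle V,LV\rangle ,
\qquad L=\Delta_f^\perp+\tfrac12+\sum_{i,j}\langle B_{ij},\cdot\,\rangle B_{ij}.
\]
One has $LH=H$. The \emph{translation fields} $y^\perp$ satisfy $Ly^\perp=\frac12y^\perp$, and the \emph{rotation fields} $(Ax)^\perp$, $A\in\mathfrak{so}(N)$, lie in $\ker L$. If the centre and the scale move with velocities $y$ and $\tau$, the second variation of $F$ is a positive multiple of
\[
Q(V)+\int_M\Big(-2\tau\langle V,H\rangle-\tau^2|H|^2+\langle V,y\rangle-\tfrac12|y^\perp|^2\Big);
\]
see \cite{CM,ALW,LLue}. Maximizing in $y$ and $\tau$, we see that $M$ is $F$-stable if and only if
\begin{equation}\label{stab}
Q(V)+\|P_HV\|^2+\tfrac12\|P_TV\|^2\ge0
\end{equation}
for all compactly supported $V$. Here $P_H$ and $P_T$ are the orthogonal projections onto $\R H$ and onto the translation fields.

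A submanifold is \emph{asymptotically conical} if, outside a compact set, it is a normal graph over a cone with smooth embedded link, and the $j$-th derivative of the graph is $O(r^{-1-j})$ for $j\le10$. On such a self-shrinker $|B|\le C\jx^{-1}$, and $L$ has discrete spectrum.

\subsection{Invariant submanifolds}
Write $\R^7=\operatorname{Im}\Hq\oplus\Hq$. The group $U(2)=(\mathbb S^3\times\mathbb S^1)/\pm1$ acts by $(y,z)\mapsto(gy\bar g,gze^{-i\theta})$. For $q\in\mathbb S^3$ put $I_1=qi\bar q$, $I_2=qj\bar q$, $I_3=qk\bar q$, and let $Y_1,Y_2,Y_3$ be the vector fields $qi,qj,qk$. A curve $(a(s),b(s))$ with $a,b>0$ and $(a',b')=(\sin\psi,\cos\psi)$ generates the invariant submanifold
\[
x(s,q)=(a\,I_1,\ b\,q).
\]
Define $\rho$ and $\chi$ by $a=\rho\cos\chi$ and $b=2\rho\sin\chi$. We use throughout the abbreviations
\begin{gather*}
c=\cos\chi,\qquad\sigma=\sin\chi,\qquad\beta=\cot^2\chi,\qquad\delta=2\chi-\psi,\qquad X=2\tan\chi\tan\psi,\\
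\xi=2\sigma\cos\psi+c\sin\psi,\qquad \eta=c\cos\psi-2\sigma\sin\psi=c\cos\psi\,(1-X),\qquad h=\rho\eta,\\
\omega=\frac{r^2}{\rho^2}=1+3\sigma^2=\xi^2+\eta^2,\qquad E=\frac{2\sigma\xi}{\cos\psi}=4\sigma^2+c^2X,\qquad\vartheta=\frac{h^2}{r^2}=\frac{\eta^2}\omega .
\end{gather*}
Note that $\chi'=\eta/(2\rho)$. The fields $\partial_s$, $Y_1/b$, $Y_2/(2\rho)$, $Y_3/(2\rho)$ give the orthonormal frame
\[
e_0=(\sin\psi\,I_1,\cos\psi\,q),\quad e_1=(0,qi),\quad e_2=(-cI_3,\sigma qj),\quad e_3=(cI_2,\sigma qk).
\]
An orthonormal normal frame is
\[
\nu_1=(\cos\psi\,I_1,-\sin\psi\,q),\qquad\nu_2=(-\sigma I_3,-cqj),\qquad\nu_3=(\sigma I_2,-cqk),
\]
and $x=\rho\xi e_0+h\nu_1$. With $P=2c\cos\psi-\sigma\sin\psi$, the derivatives of the normal frame are
\begin{equation}\label{table}
\begin{array}{c|ccc}
&\nu_1&\nu_2&\nu_3\\\hline
\partial_s&-\psi'e_0&\chi'e_2&\chi'e_3\\
Y_1&-\sin\psi\,e_1&\sigma c\,e_3+(1+\sigma^2)\nu_3&-\sigma c\,e_2-(1+\sigma^2)\nu_2\\
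Y_2&Pe_2+\xi\nu_2&\eta e_0-\xi\nu_1&-c\,e_1\\
Y_3&Pe_3+\xi\nu_3&c\,e_1&\eta e_0-\xi\nu_1
\end{array}
\end{equation}
Hence $H=(\psi'+\sin\psi/b-P/\rho)\nu_1$. Since $2\sigma(\eta-P)+\sin\psi=-\sin\delta$, equation \eqref{shr} becomes
\begin{equation}\label{ode}
\delta'+\frac{\sin\delta}b=\frac h2 .
\end{equation}
For a graph $a=a(b)$ the same equation reads
\begin{equation}\label{graph}
\frac{a_{bb}}{1+a_b^2}+\frac{a_b}b=\frac{2a-\frac12ba_b}{a^2+\frac14b^2}-\frac{a-ba_b}2 .
\end{equation}

\subsection{One-dimensional estimates}
We shall use the following standard substitution many times.

\begin{lem}\label{gs}
Let $d\mu=\mu(s)\,ds$ have smooth positive density on $(0,\infty)$, and put $\Delta_\mu u=(\mu u')'/\mu$.
\begin{enumerate}
\item[(a)] Let $\phi>0$ be $C^1$ and piecewise $C^2$ on an open interval $I$. If $w\in C^1_c(0,\infty)$ vanishes at the endpoints of $I$, then $\int_Iw'^2d\mu\ge-\int_I\phi^{-1}(\Delta_\mu\phi)\,w^2d\mu$.
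\item[(b)] Let $\mathcal U(s)$ be a symmetric matrix, and let $\Phi$ be a solution of $\Delta_\mu\Phi=\mathcal U\Phi$ with positive components. For compactly supported $w$ with components $w_i=\Phi_ig_i$,
\[
\int\big(|w'|^2+\langle\mathcal Uw,w\rangle\big)d\mu=\int\Big(\sum_i\Phi_i^2g_i'^2-\sum_{i<j}\mathcal U_{ij}\Phi_i\Phi_j(g_i-g_j)^2\Big)d\mu .
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $w$ compactly supported where $\phi>0$, integration by parts gives
\[
\int\big(w'^2+\phi^{-1}(\Delta_\mu\phi)w^2\big)d\mu=\int\phi^2\big((w/\phi)'\big)^2d\mu .
\]
Part (a) follows by approximation, and (b) by summing over the components.
\end{proof}

\section{The profile curve}\label{s3}

\subsection{Shooting}
The left side of \eqref{graph} equals $b^{-1}(b\sin\psi)_b/\cos\psi$. Integrating and applying the contraction principle gives, for each $a_0>0$, a unique smooth even solution near $b=0$ with $a(0)=a_0$. It depends smoothly on $a_0$ and on parameters in the equation. The corresponding submanifold is smooth across $b=0$. Indeed, it is parametrized by the embedding $(I,z)\mapsto(a(|z|)I,z)$ of the Hopf line bundle
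\[
\{(I,z)\in\mathbb S^2\times\Hq:\ Iz=zi\}\cong\mathcal O_{\mathbb{CP}^1}(-1).
\]
We take $s=0$ at $b=0$. As long as $h>0$, define $\lambda$ by $\delta'=2\lambda\chi'$, and put $\ell=1-\lambda$. From \eqref{ode} and $h'=-\rho\xi\psi'$ we get
\begin{equation}\label{rel}
\psi'=\frac{\ell\eta}\rho,\qquad h'=-\frac{\ell\xi}\rho h,\qquad\rho^2-2\lambda=\frac{\sin\delta}{\sigma\eta},\qquad\lambda(0)=\frac{a_0^2}4 .
\end{equation}

Call the solution \emph{admissible} on $[0,s_0)$ if $0<\lambda<\frac12$ there. In this case $h$ stays positive by \eqref{rel}, and $\chi'<\psi'<2\chi'$. Since $\partial\eta/\partial\psi=-\xi$, for $0<s\le s_0$ we have
\begin{equation}\label{box}
\chi<\psi<2\chi,\quad0<\eta<1-3\sigma^2,\quad 0<X<1,\quad\beta>2,\quad6\sigma^2<E<\omega<2 .
\end{equation}
The functions $\chi,\psi,\rho,r,E$ have positive derivative, while $h,\eta,\vartheta$ decrease. Moreover
\begin{equation}\label{convex}
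0\le a_b\le3,\qquad|a-ba_b|\le5 .
\end{equation}
So an admissible solution continues as a graph until $\lambda$ reaches $0$ or $\frac12$.

Write $\partial=b\,\frac d{db}$. Then
\[
\partial\log\rho^2=2E-6\sigma^2,\qquad\partial\log h=-\ell E,\qquad\partial\sin\delta=2\lambda\sigma\eta\,(1+E-6\sigma^2).
\]
Differentiating $\lambda=\rho^2\big(\frac12-\frac{\sin\delta}{bh}\big)$, we obtain
\begin{equation}\label{lam}
\partial\lambda=\lambda(E-1)+\big(\tfrac12\rho^2-\lambda\big)(1-\ell E).
\end{equation}

\begin{prop}\label{shoot}
There is $a_*\in(0,\sqrt2)$ such that the solution with $a_0=a_*$ is admissible on $[0,\infty)$, while every solution with $a_0<a_*$ ceases to be admissible by reaching $\lambda=0$.
\end{prop}

\begin{proof}
Let $\mathcal E_0$ and $\mathcal E_{1/2}$ be the sets of $a_0\in(0,\sqrt2)$ for which $\lambda$ first leaves $(0,\frac12)$ through $0$ and through $\frac12$, respectively. At the exit point \eqref{lam} gives
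\[
2\,\partial\lambda=\rho^2(1-E)\quad\text{if }\lambda=0,\qquad2\,\partial\lambda=1-(3-\rho^2)(1-\tfrac12E)\quad\text{if }\lambda=\tfrac12 .
\]
Suppose that $\partial\lambda=0$ there. As $E<2$ and $\partial E,\partial\rho>0$, we get $\partial^2\lambda<0$ in the first case and $\partial^2\lambda>0$ in the second. Both are impossible at a first exit. The exits are therefore transversal, and the two disjoint sets are open.

For $a_0=\sqrt2$, write $\lambda=\frac12+\lambda_2b^2+O(b^4)$. Then \eqref{lam} gives
\[
8\lambda_2b^2=1-(3-\rho^2)(1-\tfrac12E)+O(b^4),
\]
so $\lambda_2>0$. Hence $\mathcal E_{1/2}$ contains all $a_0<\sqrt2$ close to $\sqrt2$.

For small $a_0$, dilate the curve by $1/a_0$. This preserves $\lambda$ and replaces the right side of \eqref{ode} by $\varepsilon h/2$, where $\varepsilon=a_0^2$. For $\varepsilon=0$ the solution has $\delta\equiv0$, and it exists for all $s$. (It generates a coassociative submanifold of \cite{HL}.) Along it $\eta=c(1-6\sigma^2)$ is positive and decreasing, $\chi'=\eta/(2\rho)$ is integrable, and $\rho\le1+s$. Thus $\eta\to0$, $\sigma^2\to\frac16$ and $E\to\frac32$. Since $\partial\log(bh)=1-E$, it follows that $bh\to0$.

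Now $D=\partial_\varepsilon\delta|_{\varepsilon=0}$ solves $bD'+D=bh/2$ and is positive for small $s>0$. So $D$ cannot be nondecreasing, and $D'(s_1)<0$ for some $s_1$. For small $\varepsilon>0$ we then have $\lambda(s_1)<0$, while $\lambda=O(\varepsilon)$ on $[0,s_1]$. Hence $\mathcal E_0$ contains all small $a_0$.

The number $a_*=\sup\{a:(0,a)\subset\mathcal E_0\}$ belongs to neither set.
\end{proof}

From now on $\Sigma$ is the self-shrinker with $a_0=a_*$.

\subsection{The conical end}
Along $\Sigma$, both $a_b$ and $a/b$ converge to some $m_*\in(0,3)$.

\begin{lem}\label{ends}
For $m$ near $m_*$ and $b$ large, \eqref{graph} has solutions $a^m(b)=b\,u(m,b^{-2})$, where $u$ is of class $C^{12}$ and
\[
u(m,\varsigma)=m+\Gamma(m)\varsigma+O(\varsigma^2),\qquad\Gamma(m)=\frac{6m}{4m^2+1}-m .
\]
\end{lem}

\begin{proof}
Put $u=a/b$, $y=b(a-ba_b)$ and $\varsigma=b^{-2}$, so that $a_b=u-y\varsigma$. With $b^2$ as time, \eqref{graph} is a smooth autonomous system
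\[
\dot u=-\tfrac12y\varsigma^2,\qquad\dot\varsigma=-\varsigma^2,\qquad\dot y=\tfrac14(1+u^2)\big(y-2\Gamma(u)\big)+O(\varsigma).
\]
The centre manifold theorem gives a locally invariant $C^{12}$ graph $y=y(u,\varsigma)$ near $(m_*,0)$. It contains the equilibria $y=2\Gamma(u)$, $\varsigma=0$. On this graph the system reduces to the regular equation $du/d\varsigma=y(u,\varsigma)/2$, which we solve with $u=m$ at $\varsigma=0$.
\end{proof}

Consider two solutions of \eqref{graph} that satisfy \eqref{convex} on an interval starting at a large $b_1$, and that agree at $b_1$. By the mean value theorem, their difference $w$ solves $w_{bb}=\alpha_1w_b+\alpha_0w$ with $\alpha_1\ge b/2-C$ and $|\alpha_0|\le C$. If $w_b(b_1)>0$, the inequalities $w_b>w\ge0$ therefore persist. Next, regard $\delta'=h/2-\sin\delta/b$ as a function of $(b,a,a_b)$. Its derivative in $a$ is bounded, and its derivative in $a_b$ is at most $-b/8$. We conclude:
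\begin{equation}\label{comp}
\text{if $w_b(b_1)>0$, then $w$ grows at least exponentially, and the upper solution has smaller $\delta'$.}
\end{equation}

Choose $m$ so that $a^m$ agrees with the profile of $\Sigma$ at $b_1$. Both grow linearly, so they coincide by \eqref{comp}, and $m=m_*$. Thus $\Sigma$ is asymptotically conical. Since $\delta$ is increasing, \eqref{ode} gives
\begin{equation}\label{hlow}
\liminf_{b\to\infty}\,bh\ge2\lim_{b\to\infty}\sin\delta>0 ,
\end{equation}
and so $\Gamma(m_*)>0$. For $m$ near $m_*$, Lemma \ref{ends} now shows that $h>0$ and $\ell\to(m^2+\frac14)/(m^2+1)<1$ along $a^m$, uniformly in $m$. After increasing $b_1$, we have $\delta'>0$ along each $a^m$ on $[b_1,\infty)$.

For small $p$, let $a_p^{\rm in}$ be the solution with $a_0=a_*+p$. Let $a_p^{\rm out}$ be the solution $a^m$ that has the same value at $b_1$, and define the $C^1$ function
\[
\varphi(p)=(a^{\rm in}_p-a^{\rm out}_p)_b(b_1).
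\]

\begin{lem}\label{sign}
We have $\varphi(0)=0$, and $\varphi(p)>0$ for small $p<0$. In particular $\varphi'(0)\le0$.
\end{lem}

\begin{proof}
For small $p<0$, the solution $a^{\rm in}_p$ is admissible up to a point beyond $b_1$ at which $\delta'=0$. If $\varphi(p)\le0$, then \eqref{comp} would give $\delta'>0$ at that point.
\end{proof}

\section{Lower bounds for the index form}\label{s4}

Let $v_*=\cos\psi\,\partial_pa_p^{\rm in}|_{p=0}$, so that $L(v_*\nu_1)=0$ and $v_*(0)=1$. This section proves the following statement, in which eigensections are understood to be in $L^2$.

\begin{prop}\label{spec}
Regard $\Sigma$ as a self-shrinker in $\R^N$, $N\ge7$. The eigensections of $-L$ with negative eigenvalue are spanned by $H$ and the translation fields. If $\varphi'(0)<0$, then $\ker L$ consists of the rotation fields. If $\varphi'(0)=0$, then $\ker L$ is the orthogonal sum of the rotation fields and $\R v_*\nu_1$, and $v_*=O(r)$ changes sign exactly once.
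\end{prop}

\subsection{Separation of variables}
Assume first that $N=7$. On functions of $s$ we have $\Delta_f=\Delta_\mu$ with $\mu=\rho^2b\,e^{-f}$. Put $\A=4\rho^2(\Delta_f+\frac12)$. The equation $\Delta_fx=-x/2$ gives
\begin{equation}\label{Aab}
\A a=8a,\qquad\A b=(3+\beta)b .
\end{equation}
Let $V=v\nu_1+w_2\nu_2+w_3\nu_3$. By \eqref{table},
\begin{align*}
4\rho^2\big(|\nabla^\perp V|^2-|\nabla^\perp_{e_0}V|^2\big)={}&\sigma^{-2}\Big[(Y_1v)^2+\big(Y_1w_2-(1+\sigma^2)w_3\big)^2+\big(Y_1w_3+(1+\sigma^2)w_2\big)^2\Big]\\
&+\sum_{i=2,3}\Big[(Y_iv-\xi w_i)^2+(Y_iw_i+\xi v)^2\Big]+(Y_2w_3)^2+(Y_3w_2)^2,\\
4\rho^2|S_V|^2={}&4\rho^2|S_{\nu_1}|^2v^2+2(\eta^2+c^2)(w_2^2+w_3^2).
\end{align*}

Complexify, and put $Y_\pm=Y_2\pm\mathrm iY_3$ and $w_\pm=(w_2\pm\mathrm iw_3)/\sqrt2$. Let $\mathcal H_{k,l}$ be the space of spherical harmonics of degree $k$ on $\mathbb S^3$ with $Y_1u=\mathrm il\,u$. For $l\in\{-k,-k+2,\dots,k\}$ it has dimension $k+1$ and is irreducible under left multiplication. Otherwise it is zero. Write $K=k(k+2)$. The operator $Y_\pm$ maps $\mathcal H_{k,l}$ to $\mathcal H_{k,l\mp2}$ and multiplies norms by $(K-l^2\pm2l)^{1/2}$.

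The \emph{mode} $(k,l)$ consists of the fields with $v\in\mathcal H_{k,l}$ and $w_\pm\in\mathcal H_{k,l\mp2}$ for each $s$. Choose orthonormal bases of these spaces related by positive multiples of $Y_\pm$, and integrate over $\mathbb S^3$. Up to a constant factor, $Q$ splits into $k+1$ copies of each of the forms
\[
Q_{k,l}(\mathbf v)=\int_0^\infty\Big(|\mathbf v'|^2-\tfrac12|\mathbf v|^2+\frac{\langle U\mathbf v,\mathbf v\rangle}{4\rho^2}\Big)d\mu,\qquad\mathbf v=(v,w_+,w_-).
\]
A component is omitted when its space is zero. The symmetric matrix $U=U^{k,l}$ has entries
\begin{equation}\label{U}
\begin{aligned}
U_{00}&=K+l^2\beta+Z,&\qquad U_{\pm\pm}&=K-8+l^2\beta\mp2l(\beta-2)+W,\\
U_{0\pm}&=-\sqrt2\,\xi\,(K-l^2\pm2l)^{1/2},&U_{+-}&=0,
\end{aligned}
\end{equation}
where
\[
Z=2\xi^2-4\rho^2|S_{\nu_1}|^2,\qquad W=\sigma^{-2}+3\sigma^2+\xi^2-2\eta^2 .
\]
By complex conjugation we may assume $l\ge0$.

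The sphere $\{s=0\}$ has codimension two in $\Sigma$, hence zero capacity. So it suffices to estimate $Q_{k,l}$ on $C_c^\infty(0,\infty)$. Each lower bound below is the integral of a nonnegative expression, and passes to the closure by Fatou's lemma.

For $e\in\operatorname{Im}\Hq$ and $e'\in\Hq$, put $u=\langle I_1,e\rangle$ and $\tilde u=\langle q,e'\rangle$. Then
\[
e^\perp=\cos\psi\,u\,\nu_1+\frac\sigma2\sum_{i=2,3}(Y_iu)\nu_i,\qquad e'^\perp=-\sin\psi\,\tilde u\,\nu_1-c\sum_{i=2,3}(Y_i\tilde u)\nu_i .
\]
Normal parts of ambient vector fields give the following eigenfunctions, up to constant factors. Here $x=(y,z)$.
\begin{equation}\label{known}
\begin{array}{c|c|c|c}
(k,l)&\text{vector field}&\mathbf v&\text{eigenvalue of }-L\\\hline
(0,0)&x&h&-1\\
(0,2)&(0,zj)&a\sigma&0\\
(1,1)&e'&(\sin\psi,\sqrt2\,c)&-1/2\\
(1,1)&(\operatorname{Im}(z\bar e'),-ye')&\rho\,(\xi,-\sqrt2(1-3\sigma^2))&0\\
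(2,0)&e&(\cos\psi,\sigma,\sigma)&-1/2\\
(2,0)&(e\times y,0)&(0,a\sigma,-a\sigma)&0\\
(3,1)&\langle x,e'\rangle e-\langle x,e\rangle e'&\rho\,(\xi,\sqrt2,\sqrt6\,\sigma^2)&0
\end{array}
\end{equation}
In the last row $e$ and $e'$ are complex vectors, chosen so that $\tilde u\in\mathcal H_{1,1}$ and $u=\tilde u\,Y_+\tilde u$. One then uses $Y_+^2\tilde u=Y_-\tilde u=0$. The second and fifth rows give
\begin{equation}\label{two}
\A(a\sigma)=Wa\sigma,\qquad4\rho^2\Delta_f\cos\psi=(8+Z-4E)\cos\psi .
\end{equation}

\subsection{The invariant mode}

\begin{lem}\label{m00}
The third eigenvalue of $Q_{0,0}$ is positive. The second is positive if $\varphi'(0)<0$. If $\varphi'(0)=0$, the second is zero, with eigenfunction $v_*=O(r)$.
\end{lem}

\begin{proof}
By Lemma \ref{gs}(b), $Q_{0,0}(hg)=\int(g'^2-g^2)h^2d\mu$. Put $\zeta=1-\vartheta$ and $\gamma=\ell\xi^2$. The function $\zeta$ is increasing, and $0<\gamma<\omega\zeta<2\zeta$. For a function $\phi$ of $f$, \eqref{rel} gives
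\[
\mathcal D\phi:=\Delta_{h^2\mu}\phi+\phi=f\zeta\,\phi_{ff}+(2-f-\gamma)\phi_f+\phi .
\]
We claim that $\gamma<\frac32$ wherever $f\le\frac12$. This is clear if $\sigma^2\le\frac16$. If $\sigma^2>\frac16$, then by \eqref{rel}
\[
\eta=c(1-6\sigma^2)\cos\delta+2\sigma(2-3\sigma^2)\sin\delta<2\sigma^2(2-3\sigma^2)\rho^2\eta\le\tfrac23\rho^2\eta .
\]
Hence $r^2=\omega\rho^2>\frac94$, so $f>\frac12$. This proves the claim.

Let $\bar\gamma(s)=\max_{[0,s]}\gamma$. Define $s_1<s_2$ by $f(s_1)+\bar\gamma(s_1)=2$ and $f(s_2)=2$. Then $f(s_1)>\frac12$, and $2\zeta>2-f$ on $[s_1,s_2]$. We give a positive function $\phi$ with $\mathcal D\phi\le0$ on each of the three intervals.

On $(0,s_1)$ take $\phi=f(s_1)-f$, for which $\mathcal D\phi=\gamma-\bar\gamma(s_1)$. On $(s_2,\infty)$ take $\phi=f-2$, for which $\mathcal D\phi=-\gamma$. On $(s_1,s_2)$ take the $C^1$ function equal to $\frac52-f-\frac1f$ for $f\le1$, and to $f-\frac12f^2$ for $f\ge1$. In these two ranges we have, respectively,
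\begin{align*}
\mathcal D\phi&=\frac{(2-f)^2-4\zeta}{2f^2}-\gamma\,(f^{-2}-1)<0,\\
\mathcal D\phi&=\tfrac12(2-f)^2-f\zeta+\gamma(f-1)\le\tfrac12(2-f)(2-f-2\zeta)<0 .
\end{align*}
On none of the intervals does $\mathcal D\phi$ vanish identically. By the identity in the proof of Lemma \ref{gs}, $Q_{0,0}$ is positive definite on functions vanishing at $s_1$ and $s_2$. So the third eigenvalue is positive.

By Sturm's oscillation theorem, the number of zeros of $v_*$ is the number of negative eigenvalues, which is one or two. On $[b_1,\infty)$ we have
\[
\partial_pa^{\rm in}_p|_{p=0}=\partial_pa^{\rm out}_p|_{p=0}+\varphi'(0)\,y_0,
\]
where $y_0$ solves the linearization of \eqref{graph} with $y_0(b_1)=0$ and $(y_0)_b(b_1)=1$. The first term is $O(b)$. The function $y_0$ is positive and grows at least exponentially, as in \eqref{comp}. It is not in $L^2$, because $\partial_ma^m\sim b$ is, and infinity is in the limit point case.

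If $\varphi'(0)<0$, then $v_*\notin L^2$ and $v_*$ is eventually negative. So it has exactly one zero, and the second eigenvalue is positive. If $\varphi'(0)=0$, then $v_*=O(r)$ is an eigenfunction with eigenvalue zero, which can only be the second.
\end{proof}

\subsection{The modes containing translations}
We shall use the identities
\begin{equation}\label{r}
\Delta_fr=\frac{3+\vartheta}r-\frac r2,\qquad\Delta_f\frac1r=\frac1{2r}-\frac{1+3\vartheta}{r^3},
\end{equation}
which follow from $\Delta_fr^2=8-r^2$ and $r'^2=1-\vartheta$.

\begin{lem}\label{m11}
The only nonpositive eigenvalues of $Q_{1,1}$ are $-\frac12$ and $0$, and they are simple.
\end{lem}

\begin{proof}
Let $L_*=\Delta_f+\frac12+(1+3\vartheta)/r^2$, and let $s_0$ be the point where $r^2=4+4\vartheta$. By \eqref{r}, the function $\phi=r(s_0)^2/r-r$ satisfies $L_*\phi=4(\vartheta(s_0)-\vartheta)/r$. As $\vartheta$ decreases, $\phi L_*\phi\le0$. By Lemma \ref{gs}(a), the form of $-L_*$ is nonnegative on functions vanishing at $s_0$.

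In this mode $U_{00}=3+\beta+Z$, $U_{0+}=-2\sqrt2\,\xi$ and $U_{++}=3\sigma^2+\xi^2-2\eta^2$. By \eqref{box},
\[
U_{++}-\frac{U_{0+}^2}{3+\beta}>-\frac65-2\eta^2>-\frac4\omega\Big(1+\frac{3\eta^2}\omega\Big)=-4\rho^2\,\frac{1+3\vartheta}{r^2}=:Z_* .
\]
Thus $U-\operatorname{diag}(Z,Z_*)$ is positive definite. By Lemma \ref{m00}, $Q_{1,1}$ is then positive definite on the subspace $\{v\perp h,\ w_+(s_0)=0\}$, which has codimension two. The two eigenvalues are given by \eqref{known}.
\end{proof}

\begin{lem}\label{m20}
The only nonpositive eigenvalues of $Q_{2,0}$ are $-\frac12$ and $0$, and they are simple.
\end{lem}

\begin{proof}
The form splits into an odd part ($v=0$, $w_+=-w_-$) and an even part ($w_+=w_-$). The odd part has the positive null function $a\sigma$, so it is nonnegative with simple kernel. It remains to show that the even part is positive definite on a hyperplane.

Write $\mathbf v=(g_1\cos\psi,g_2\sigma,g_2\sigma)$, and put
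\[
m_1=\cos^2\psi,\quad m_2=2\sigma^2,\quad m=m_1+m_2,\quad m_0=\frac{m_1m_2}m,\quad\theta=\frac{m_2}m .
\]
With $g=(1-\theta)g_1+\theta g_2$ and $G=g_1-g_2$, Lemma \ref{gs}(b) gives
\begin{equation}\label{ladder}
Q_{2,0}=\int\Big[m(g'+\theta'G)^2-\tfrac12mg^2\Big]d\mu+\int\Big[m_0G'^2-\tfrac12m_0G^2+\frac{2\xi\sigma\cos\psi}{\rho^2}G^2\Big]d\mu .
\end{equation}

\emph{Step 1: a weighted Poincar\'e inequality for $g$.} We follow the one-dimensional method of \cite{CW}. Let $\phi=-\Delta_fr/m$ and $j=rm'/(r'm)$. From \eqref{rel} and \eqref{r},
\[
\phi'=\frac{(1+\epsilon)r'}{2m},\qquad\epsilon=\frac2{r^2}\Big[3+3j+\vartheta(3+j+2\ell\omega)\Big]-j,\qquad j=\frac{2\omega\eta}{\xi m}\,(\sigma c-\ell\sin\psi\cos\psi).
\]
We claim that $\epsilon>2\eta$. Since $\chi<\psi<2\chi$ and $\chi+\psi<\frac\pi2$, we have $\frac12\sigma c\le\ell\sin\psi\cos\psi\le2\sigma c$. Since $\partial\xi/\partial\psi=\eta>0$, we have $\xi\ge3\sigma c$.

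Next, $\omega\le2m$, which is equivalent to $c^2\le2\cos^2\psi$. For $\sigma^2\le\frac16$ this follows from $\cos\psi\ge1-2\sigma^2$. For $\sigma^2\ge\frac16$ it follows from $X<1$, which gives $\cos^2\psi\ge\frac49$. Altogether,
\[
-\tfrac43\eta\le j\le\tfrac23\eta .
\]
The bracket in the formula for $\epsilon$ is therefore at least $3+3j+\frac{11}6\eta^2$, which is positive.

By \eqref{rel} and $\delta<\chi$ we have $\rho^2\eta<1+\eta<3-\omega$. Hence $r^2\eta<\omega(3-\omega)\le\frac94$, and
\[
\epsilon\ge\tfrac89\eta\big(3+3j+\tfrac{11}6\eta^2\big)-j .
\]
The right side is affine in $j$. It exceeds $2\eta$ at $j=\frac23\eta$. At $j=-\frac43\eta$ it equals $\eta\big(4-\frac{32}9\eta+\frac{44}{27}\eta^2\big)\ge\frac{56}{27}\eta$. This proves the claim.

So $\phi$ is increasing, and it has one zero $s_0$. If $g(s_0)=0$, then $g(s)^2\le\phi(s)\int_{s_0}^sg'^2/\phi'$ by Cauchy--Schwarz. We integrate against $m\,d\mu$ and use $\int_s^\infty\phi m\,d\mu=-\int_0^s\phi m\,d\mu=\mu r'$. This gives
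\[
\frac12\int mg^2d\mu\le\int\frac{mg'^2}{1+\epsilon}\,d\mu .
\]
Since $(g'+\theta'G)^2\ge g'^2/(1+\epsilon)-\theta'^2G^2/\epsilon$, the first integral in \eqref{ladder} is at least
\[
-\int\frac{\Omega_1}{4\rho^2}\,m_0G^2d\mu,\qquad\Omega_1=\frac{4\rho^2m\theta'^2}{\epsilon\,m_0}=\frac{8c^2\cos^2\psi\;\eta^2(1+\ell X)^2}{\epsilon\,m^2}.
\]
As $m\ge\cos^2\psi+\frac12\sin^2\psi\ge\cos\psi$ and $\eta\le1-X$, we obtain
\begin{equation}\label{O1}
\Omega_1<4\eta(1+X)^2\le4\eta+4X+4X(1-X)\le2+4X+4\eta^2 .
\end{equation}

\emph{Step 2: a Hardy inequality for $G$.} We apply Lemma \ref{gs}(a) with the measure $m_0\,d\mu$ and the function $G_0=ac^2=a^3/\rho^2$. The chain rule and \eqref{Aab} give
\[
\frac{\A G_0}{G_0}=6+12\sigma^2-(2-6\tan^2\chi)\eta^2,\qquad(\log G_0)'=\frac{\sin\psi-\sigma\eta}{\rho c}\ge0 .
\]
Also $(\log m_0)'\le(\log m_2)'=c\eta/(\rho\sigma)$, because $m_2/m_1$ increases. So the second integral in \eqref{ladder} is at least $\int\Omega_2\,m_0G^2/(4\rho^2)\,d\mu$, where
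\[
\Omega_2=4E+\frac{4\xi\cos\psi}\sigma-\frac{\A G_0}{G_0}-\frac{4\eta\sin\psi}\sigma+4\eta^2 .
\]
Using $\xi\cos\psi-\eta\sin\psi=2\sigma$, and then $\eta^2\le c^2(1-X)$, we find
\[
\Omega_2=2+4X+4\sigma^2(1-X)+6(1-\tan^2\chi)\eta^2\ge2+4X+4\eta^2 .
\]
By \eqref{O1}, $\Omega_2>\Omega_1$. Hence $Q_{2,0}\ge0$ on the hyperplane $g(s_0)=0$. Equality forces $G=0$, and then $g=0$ by Step 1.
\end{proof}

\subsection{The remaining modes}

\begin{lem}\label{high}
The forms $Q_{0,2}$ and $Q_{3,1}$ are nonnegative with simple kernel. All other $Q_{k,l}$ with $l\ge0$, apart from $Q_{0,0}$, $Q_{1,1}$ and $Q_{2,0}$, are positive definite.
\end{lem}

\begin{proof}
The first statement follows from \eqref{known} and Lemma \ref{gs}(b).

Let $l=1$ and $k\ge5$. The matrix $U^{k,1}-U^{3,1}$ has diagonal entries $K-15$. Since $\xi^2<2$, its off-diagonal entries are at most $(K-15)/3$ in absolute value. So it is positive definite.

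For the other modes, \eqref{Aab}, \eqref{two} and $a'(\cos\psi)'\le0$ give
\[
\frac{\A(a\cos\psi)}{a\cos\psi}\le16+Z-4E\le16+Z-24\sigma^2 .
\]
Apply Lemma \ref{gs}(a) to $v$ with $\phi=a\cos\psi$, and to $w_\pm$ with $\phi=a\sigma$. It then suffices to prove that the matrix $\widetilde U$ with the same off-diagonal entries as $U$ and with
\[
\widetilde U_{00}=K-16+l^2\beta+24\sigma^2,\qquad\widetilde U_{\pm\pm}=K-8+l^2\beta\mp2l(\beta-2)
\]
is positive definite. Put $S=\sum_\pm U_{0\pm}^2/\widetilde U_{\pm\pm}$.

If $l=0$ and $k\ge4$, then $S=4\xi^2K/(K-8)\le6\omega<8+24\sigma^2\le\widetilde U_{00}$.

If $l\ge2$, then $\beta>2$ gives $\widetilde U_{\pm\pm}\ge K-8+2l^2\ge K>0$. This settles the case $l=k+2$, in which only $w_+$ is present. For $2\le l\le k$ we have $S\le8(1-l^2/K)$, while
\[
\widetilde U_{00}\ge K-20+4\sigma^{-2}+24\sigma^2>K-1 .
\]
For $k=2$ this gives $S\le4<\widetilde U_{00}$, and for $k\ge3$ it gives $S\le8<\widetilde U_{00}$.
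\end{proof}

\begin{proof}[Proof of Proposition \ref{spec}]
For $N=7$, Lemmas \ref{m00}--\ref{high} show that \eqref{known} lists all eigenfunctions with nonpositive eigenvalue, except possibly $v_*$. The spaces of translation fields and of rotation fields are invariant under left multiplication. They therefore contain all $k+1$ copies of each listed eigenfunction. A second eigenfunction changes sign exactly once.

For $N>7$, the operator $L$ acts on each additional normal direction as $\Delta_f+\frac12$. On functions with values in $\mathcal H_{k,l}$, the potential that replaces $U$ is $K+l^2\beta$. For odd $k$ it is at least $3+\beta$, and for even $k\ge2$ it is at least $8$. Equality holds only for $(1,\pm1)$ and $(2,0)$. By \eqref{Aab} these modes are nonnegative, and their kernel consists of the coordinate functions, which give rotation fields. For $k=0$ the first two eigenfunctions are $1$ and $2-f$, with eigenvalues $-\frac12$ and $\frac12$. The first gives a translation field.
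\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{s5}

We test \eqref{stab} with the fields that M.~Micallef \cite{Mic} used for stable minimal surfaces in $\R^4$.

\begin{proof}[Proof of Theorem \ref{thm2}]
If $H\equiv0$, then $M$ is a smooth cone, hence a plane. Assume $H\not\equiv0$. Let $J$ be the rotation by $\pi/2$ of the oriented normal bundle. It is parallel, and we extend it by zero to tangent vectors. Put
\[
\mathbf c=\int_MJH\in\R^{n+2},\qquad\Omega=\int_MJ\in\mathfrak{so}(n+2).
\]
An orthogonal symmetry $g$ of $M$ takes $J$ to $\pm J$. Then $g\mathbf c=\pm\mathbf c$ and $g\Omega g^{-1}=\pm\Omega$, with the same sign. Either symmetry assumption therefore gives $\mathbf c=0$ or $\Omega=0$.

Let $y_1,\dots,y_{n+2}$ be an orthonormal basis, and put $V_i=Jy_i^\perp$. Then $\sum|V_i|^2=2$ and $\sum|\nabla^\perp V_i|^2=|B|^2=\sum|S_{V_i}|^2$. Hence $\sum Q(\phi V_i)=\int_M(2|\nabla\phi|^2-\phi^2)$ for every cut-off function $\phi$. Letting $\phi\to1$ in \eqref{stab} gives
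\begin{equation}\label{sum}
\Vol_f(M)\le\frac{|\mathbf c|^2}{\|H\|^2}+\frac12\sum_i\|P_TV_i\|^2 .
\end{equation}
Each of the two terms on the right is at most the weighted volume $\Vol_f(M)$.

Suppose that $\mathbf c=0$. Then \eqref{sum} forces each $V_i$ to be a translation field, so $(LJ-JL)y_i^\perp=0$. The operator $LJ-JL$ has order zero, so it vanishes, and $L(JH)=JH$. Thus $Q(\phi JH)=\int_M(|\nabla\phi|^2-\phi^2)|H|^2\to-\|H\|^2$. But $JH$ is orthogonal to $H$ and, since $\mathbf c=0$, to the translation fields. This contradicts \eqref{stab}.

So $\Omega=0$, and $P_TV_i=0$ for all $i$. Now \eqref{sum} is the equality case of Cauchy--Schwarz, so $JH$ is a nonzero constant vector. Since $\langle x,JH\rangle=0$, the self-shrinker is a hypersurface of $(JH)^\perp$. It is $F$-stable there, and Theorem \ref{thmCM} applies.
\end{proof}

\section{Proof of the main result}\label{s6}

In this section $\Sigma\subset\R^N$ denotes either the self-shrinker of Section \ref{s3} or the M\"obius shrinker in $\R^4$. The latter is embedded and asymptotically conical. By \cite{BLZ} it is $F$-stable, and its Jacobi fields are the rotation fields. There are two cases.

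\emph{Case A: $\ker L$ consists of rotation fields.} We set $p=0$, $\varphi=0$ and $\Sigma^0=\Sigma$.

\emph{Case B: $\Sigma$ is the self-shrinker of Section \ref{s3}, and $\varphi'(0)=0$.} By Lemma \ref{m00} this condition does not depend on $b_1$, so we may assume $v_*(b_1)<0$. Let $\kappa(b)$ be a cut-off function rising from $0$ to $1$ on $[b_1,b_1+1]$. Let $\Sigma^p$ have the profile $(1-\kappa)a_p^{\rm in}+\kappa a_p^{\rm out}$. These submanifolds are asymptotically conical, uniformly in $p$. Their normal velocity $\dot\Sigma^p$ is $O(\jx)$, and $\dot\Sigma^0=v_*\nu_1$. On $\Sigma^p$,
\begin{equation}\label{defect}
H+\tfrac12x^\perp=\varphi(p)\,\Xi_p ,
\end{equation}
where $\Xi_p$ is supported in $b_1\le b\le b_1+1$ and depends continuously on $p$ in $C^1$. Linearizing gives $\Xi_0=-L(\kappa\cos\psi\,y_0\,\nu_1)$, with $y_0$ as in Lemma \ref{m00}. Green's formula and the constancy of the Wronskian show that $\int\langle\Xi_0,\dot\Sigma^0\rangle$ is a positive multiple of $-v_*(b_1)$. Thus
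\begin{equation}\label{c0}
c_0:=\|\dot\Sigma^0\|^{-2}\int_\Sigma\langle\Xi_0,\dot\Sigma^0\rangle>0 .
\end{equation}
Together with Lemma \ref{sign}, this will drive negative values of $p$ towards zero.

\subsection{Flows close to the self-shrinker}
All flows below are closed, smooth and embedded, and their area ratios are bounded by a fixed constant. We use the pseudolocality theorem \cite[Theorem 1.5]{INS}, which holds in every codimension. For each $\iota>0$ it gives $\iota_1,\iota_2>0$ with the following property. If $M_{t_0}$ is a graph of slope at most $\iota_1$ in a cylinder of radius $r$ centred on $M_{t_0}$, then $M_t$ is a graph of slope at most $\iota$ in the concentric cylinder of radius $\iota_2r$, for $t-t_0<(\iota_2r)^2$. We fix $\iota$ so small that such graphs satisfy interior curvature estimates of all orders \cite{Wh}.

Fix $\alpha\in(0,1)$ such that $-L$ has no eigenvalue in $(0,\alpha/2]$. For $t<0$ put $\varrho=(|x|^2-t)^{1/2}$, and define a truncated distance $d_p$ by
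\[
d_p^2=\varrho^2\,\Psi\big(\operatorname{dist}(x,\sqrt{-t}\,\Sigma^p)^2/\varrho^2\big).
\]
Here $\Psi$ is smooth and nondecreasing, equal to the identity near $0$, and constant beyond a value so small that $d_p^2$ is $C^2$.

Given a large $R$, we call a flow starting at time $-2$ \emph{$(p,\varepsilon)$-close} if
\begin{enumerate}
\item[(1)] $d_p\le\varepsilon\varrho^{1+\alpha}$ on $M_{-2}$, and
\item[(2)] in $B_R$, $M_{-2}$ is a normal graph over $\sqrt2\,\Sigma^p$ with $C^1$ norm at most $\iota_0$.
\end{enumerate}
The constant $\iota_0$ is fixed so small that pseudolocality applies to such graphs at a scale comparable to $\varrho$.

\begin{lem}\label{barrier}
If a flow is $(p,\varepsilon)$-close and $|\varphi(p)|\le\varepsilon$, then for $t<0$
\[
d_p\le\varepsilon\big(|x|^2+2(-t/2)^{-C}\big)^{(1+\alpha)/2}\quad\text{on }M_t,
\]
where $C$ depends only on $\Sigma$.
\end{lem}

\begin{proof}
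For an ambient function $u$ we have $(\frac d{dt}-\Delta)u=\partial_tu-\operatorname{tr}_{TM}\overline\nabla{}^2u$ along the flow. Let $u$ be the squared distance to $\sqrt{-t}\,\Sigma^p$, and consider a point $y+\nu$, with $\nu$ a short normal vector at $y\in\sqrt{-t}\,\Sigma^p$. There $\frac12\overline\nabla{}^2u$ is the identity on the normal space and $-S_\nu(1-S_\nu)^{-1}$ on the tangent space (cf.\ \cite{AmS}). Its trace on any $n$-plane is thus at least $-\langle H,\nu\rangle-C|\nu|^2/\varrho^2$. By \eqref{defect}, $\frac12\partial_tu\le-\langle H,\nu\rangle+C|\varphi||\nu|/\varrho$. Hence
\[
\big(\tfrac d{dt}-\Delta\big)d_p^2\le C\varrho^{-2}d_p^2+C\varphi(p)^2
\]
where $d_p$ is not truncated. Elsewhere the inequality is trivial, since its left side is bounded and $d_p/\varrho$ is bounded below.

If $k(t)\ge2$ and $k'\ge C'k/(-t)$ with $C'$ large, then $\varepsilon^2(|x|^2+k(t))^{1+\alpha}$ is a supersolution of this inequality. The maximum principle concludes the proof.
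\end{proof}

\begin{lem}\label{graphical}
Fix $\theta\in(0,\frac18)$. Let $R$ be large, and let $\varepsilon$ be small depending on $R$. A $(p,\varepsilon)$-close flow with $|\varphi(p)|\le\varepsilon$ has the following properties for as long as it exists.
\begin{enumerate}
\item[(a)] In $\theta R/4\le|x|\le3R/4$ and for $t\le1$, it is locally a single graph of slope at most $\iota$.
\item[(b)] In $B_{R/2}$ and for $t\le-\theta^2/2$, it is a normal graph over $\sqrt{-t}\,\Sigma^p$ of small slope. For $t\ge-\frac32$, the $C^1$ norm of this graph tends to zero with $\varepsilon$.
\end{enumerate}
\end{lem}

\begin{proof}
By comparison with shrinking spheres, $M_t$ stays within a bounded distance of $M_{-2}$. So (a) follows from pseudolocality at a scale comparable to $\theta R$.

Suppose that the $C^1$ norm in $B_{R/2}$ is at most $\iota_0$ at some time $t\le-\theta^2/2$. By pseudolocality and (a), the flow remains a graph for a further time comparable to $\theta^2$. At the end of this time its curvature is bounded independently of $\varepsilon$, and its height is $O(\varepsilon)$ by Lemma \ref{barrier}. By interpolation its $C^1$ norm is $O(\varepsilon^{1/2})$. Finitely many such steps prove (b).
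\end{proof}

\subsection{Improvement of closeness}
In Case B, write $M_{-1}$ as the graph of $V$ over $\Sigma^p$. We call the flow \emph{$p$-balanced} if $\int_{\Sigma^p\cap B_{R/4}}\langle V,\dot\Sigma^p\rangle e^{-f}=0$.

\begin{lem}\label{decay}
There are constants $\theta,\varkappa,c_1,C_1>0$, an arbitrarily large $R$, and $\bar\varepsilon>0$ with the following property. Let $M_t$ be $(p,\varepsilon)$-close and defined up to time $-\theta^2/2$, with $|p|,\varepsilon\le\bar\varepsilon$. In Case B assume $\varphi(p)=\varkappa\varepsilon$. Then there are $O\in SO(N)$, $y\in\R^N$, $t_1$ and $p'$, with
\[
|O-\mathrm{Id}|+|y|+|t_1|+|p'-p|\le C_1\varepsilon,
\]
such that $M'_t=\theta^{-1}O^{-1}(M_{t_1+\theta^2t}-y)$ is $(p',\varepsilon/2)$-close. In Case B the new flow is $p'$-balanced, and if $M_t$ is $p$-balanced then $p'-p\ge c_1\varepsilon$.
\end{lem}

\begin{proof}
\emph{Step 1: the linear estimate.} Suppose $|V_0|\le\jx^{1+\alpha}$. Let $V_0^-$ be obtained from $V_0$ by removing its components along $H$, the translation fields and $\ker L$. All these fields are $O(\jx)$. We claim that
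\begin{equation}\label{lin}
|e^{\tau L}V_0^-|\le Ce^{-\alpha\tau/2}\jx^{1+\alpha}\qquad(\tau\ge0).
\end{equation}
On a fixed ball this follows from the decay in $L^2$ and local estimates. Outside it, $|e^{\tau L}V_0^-|$ is a subsolution of $\partial_\tau-\Delta_f-\frac12-Cr^{-2}$. For $C'$ large and then $r$ large, $e^{-\alpha\tau/2}(r^{1+\alpha}-C'r^{\alpha-1})$ is a positive supersolution. The weak maximum principle in $L^2$ gives \eqref{lin}.

\emph{Step 2: linearization.} Take a sequence of flows as in the statement, with $R_i\to\infty$ and $p_i\to0$, and with $\varepsilon_i\to0$ as fast as we wish in terms of $R_i$. It suffices to prove the conclusion along a subsequence, with constants $\theta,\varkappa,c_1,C_1$ that do not depend on the sequence.

Put $\tau=-\log(-t)$, and write $(-t)^{-1/2}M_t^i$ as the graph of $V_i$ over $\Sigma^{p_i}$. By Lemmas \ref{barrier} and \ref{graphical} and Schauder estimates, a subsequence of $V_i/\varepsilon_i$ converges in $C^2_{\rm loc}$, for $-\frac32<t<-\frac12\theta^2$, to a field $V$ of polynomial growth on $\Sigma$. By \eqref{defect},
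\[
\partial_\tau V=LV+\varkappa\,\Xi_0 ,
\]
with no last term in Case A. Lemma \ref{barrier} gives $|V(0)|\le C\jx^{1+\alpha}$, with $C$ independent of $\theta$ and of $\varkappa\le1$.

Time shifts, translations and rotations of the flow $\sqrt{-t}\,\Sigma$ linearize to multiples of $e^\tau H$, $e^{\tau/2}y^\perp$ and $(Ax)^\perp$. Choose $t_1,y,O$, within $C\varepsilon_i$ of the identity, to match the corresponding components of $\varepsilon_iV(0)$.

In Case B, the coefficient of $\dot\Sigma^0$ in $V(\tau)$ is $z_0+c_0\varkappa\tau$ by \eqref{c0}. Here $|z_0|\le C$, and $z_0=0$ if the flows are balanced. Let $z_*$ be the value of this coefficient at $\tau=\log\theta^{-2}$. For $p'=p_i+\varepsilon_iz$, the balancing integral of $M'_t$, divided by $\varepsilon_i$, converges to $(z_*-z)\|\dot\Sigma^0\|^2$ locally uniformly in $z$. This follows by dominated convergence from Lemma \ref{barrier}. So we can choose $z=z_i\to z_*$ to make $M'_t$ balanced. This gives the assertions about $p'$, with $c_1=c_0\varkappa\log\theta^{-1}$ and $C_1=C_1(\theta)$.

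\emph{Step 3: the new flow is close.} Condition (2) follows from Lemma \ref{graphical}(b). The changes made in Step 2 alter the truncated distance by at most $C(\theta)\varepsilon_i\jx$. So by Lemma \ref{barrier} there is $R_\theta$, depending only on $\theta$, such that
\[
d_{p'}\le3\theta^\alpha\varepsilon_i\varrho^{1+\alpha}\quad\text{on }M'_{-2}\setminus B_{R_\theta}.
\]
Inside $B_{R_\theta}$ we use the convergence to $V$. After the changes of Step 2, what remains of $V$ is $e^{\tau L}V(0)^-$ plus a term bounded by $C(\theta)\varkappa$. By \eqref{lin},
\[
d_{p'}\le\big(C\theta^\alpha+C(\theta)\varkappa+o(1)\big)\varepsilon_i\varrho^{1+\alpha}\quad\text{on }M'_{-2}\cap B_{R_\theta}.
\]
Choosing first $\theta$ and then $\varkappa$ small gives condition (1) with $\varepsilon_i/2$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{mob}]
The self-shrinker of Proposition \ref{shoot} is properly embedded and asymptotically conical. Its affine span is $U(2)$-invariant, hence equal to $\R^7$. We have $|H|=h/2>0$. The pinching in (i) follows from \eqref{hlow} and $|B|\le C\jx^{-1}$. Part (ii) follows from Proposition \ref{spec} and \eqref{stab}.

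We turn to (iii) and Theorem \ref{mob}. In Case A fix a small $\varepsilon_0>0$ and put $p_0=0$. In Case B fix a small $p_0<0$ and put $\varepsilon_0=\varphi(p_0)/\varkappa$, which is positive by Lemma \ref{sign}.

The asymptotic cone of $\Sigma^{p_0}$ is the graph of a one-homogeneous map over an $n$-plane. Flatten $Y$ near a point, dilate, and insert the graph of a cut-off of this map. We obtain a compact set $\widehat Y$, smooth away from the origin, that agrees with the cone in $B_2$. For large $\Lambda$, let $M_{-2}$ be $\sqrt2\,\Sigma^{p_0}$ in $B_\Lambda$ and $\Lambda\widehat Y$ outside $B_{2\Lambda}$, with a cut-off of the graph over the cone in between. This is an embedded copy of $Y\#\overline{\mathbb{CP}}{}^2$, or of $Y\#\mathbb{RP}^2$ in the M\"obius case.

Its area ratios are bounded independently of $p_0$ and $\Lambda$, and they remain so along the flow by Huisken's monotonicity formula. Since $d_{p_0}\le C\Lambda^{-\alpha}\varrho^{1+\alpha}$ on $M_{-2}$, the flow is $(p_0,\varepsilon_0)$-close for large $\Lambda$. Outside $B_{R/4}$, $M_{-2}$ is locally a graph of small slope at a scale comparable to $R$. By pseudolocality the flow is regular there for $t\le1$, as long as it exists. All these properties persist under $C^1$-small perturbations, and we now consider the flow of any such perturbation.

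We iterate Lemma \ref{decay}, obtaining $(p_j,\varepsilon_j)$-close flows $M^j_t$ at the scales $\theta^j$. In Case A we take $\varepsilon_j=2^{-j}\varepsilon_0$. In Case B we take $\varepsilon_j=\varphi(p_j)/\varkappa$. Since $\varphi'(0)=0$, for small $|p_0|$ the function $\varphi$ varies by at most $\varkappa\varepsilon_j/2$ between $p_j$ and $p_{j+1}$. So $p_{j+1}<0$ and $\varepsilon_{j+1}\ge\varepsilon_j/2$, as the iteration requires. For $j\ge1$ the flows are balanced, so $p_{j+1}-p_j\ge c_1\varepsilon_j$. Hence $\sum_{j\ge1}\varepsilon_j\le|p_1|/c_1$, and $p_j\to0$ by Lemma \ref{sign}. In both cases $\sum\varepsilon_j$ is finite and small.

We must check that each $M^j_t$ stays smooth and embedded until time $-\theta^2/2$. Lemma \ref{graphical}(b) controls it in $B_{R/2}$. The complement of this ball is covered by the annuli of Lemma \ref{graphical}(a) at the stages $0,\dots,j$, together with the exterior region at stage $0$. In all these regions the flow is locally a single graph with curvature estimates throughout the time in question. So the iteration never stops.

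The space-time centres converge to a point $(x_*,T)$, and the products of the rotations converge to some $O_*$. In the coordinates of stage $j$, the point $(x_*,T)$ tends to the origin. The covering above shows that the curvature stays bounded away from $x_*$. It also gives $|B|\le C\theta^{-j}$ while $T-t$ is comparable to $\theta^{2j}$, which is the Type~I bound. Finally, Lemma \ref{barrier} and $\varepsilon_j,p_j\to0$ show that $(T-t)^{-1/2}(M_t-x_*)$ converges to $O_*\Sigma$ on compact sets. By the graphical description, the convergence is smooth and has multiplicity one. As $\Sigma$ is not flat, $(x_*,T)$ is a singular point.
\end{proof}

\end{document}
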